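# Undecidable Logical Fragments over Words

Claude

*Autonomous unpublished manuscript*

**Abstract.** It is decidable whether a regular language is definable in first-order logic with modular counting quantifiers. We show that this fails for the most basic fragments of this logic. For every $k \geq 4$, no algorithm can test whether a given regular language is definable with quantifier depth $k$. In particular, the least quantifier depth of a definable language is not computable. This holds for every number of variables from two on, and with or without successor and modular predicates. For every $j \geq 3$, definability is also undecidable for two-variable logic with at most $j$ nested modular quantifiers and no bound on the ordinary quantifiers.

The proof translates periodic tilings of the plane into actions of finite solvable groups of derived length three. A padding construction then prevents the ordinary quantifiers from distinguishing what these groups cannot distinguish.

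## 1. Introduction

By theorems of Schützenberger [12] and of McNaughton and Papert [10], a regular language is first-order definable if and only if its syntactic monoid is aperiodic. Straubing, Thérien, and Thomas added quantifiers which count positions modulo an integer. They proved that the resulting logic defines exactly those regular languages whose syntactic monoids contain only solvable groups [16]. In both cases definability is decidable, and the next question is how simple a definition can be. The usual measures are quantifier depth, alternation depth, the number of variables, and the available predicates and quantifiers. Straubing showed that several combinations of such restrictions yield classes of languages with an algebraic description [14]. Kufleitner and Lauser extended this to a general syntactic notion of *fragment* [5]. Their motivation was the problem of testing whether a language is definable in a given fragment.

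For many fragments such a test has been found. Examples are two-variable logic [17] and the dot-depth hierarchy up to level three [11]. Undecidability results have been of a different kind. There are undecidable varieties of finite monoids which were constructed for this purpose [1, 3], and Kuperberg showed that definability in positive first-order logic over ordered alphabets is undecidable [6]. We are not aware of an undecidable fragment given by the usual measures alone.

In this paper we show that bounding the quantifier depth already gives such a fragment. For every $k \geq 4$, definability in first-order logic with modular quantifiers and depth $k$ is undecidable. If the moduli are bounded, then there are only finitely many sentences of depth $k$ up to equivalence, and the problem is trivially decidable. Our result therefore means that large moduli can save quantifiers, and that no computable function of the input automaton bounds the moduli needed for this.

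We also consider two-variable logic with modular quantifiers. Straubing and Thérien characterized it algebraically and left its decidability open [15]. The question is related to computing pro-solvable closures in free groups, which is open as well; see [2]. We show that every level $j \geq 3$ of the hierarchy given by the nesting depth of modular quantifiers is undecidable. Both results follow from Theorem 1, which covers every class of formulae between a very small lower bound and these fragments.

The proof builds on several earlier ideas. Relations of a module are encoded in the second derived subgroup, as in Umirbaev's work on free solvable groups [18]; see also Kharlampovich [7]. Lohrey and Steinberg used tilings to obtain undecidability results for metabelian groups [8]. Auinger and Steinberg derived undecidable membership problems from the problem of extending partial permutations to a group in a given variety [3]. The congruences in Section 2 are the standard ones; cf. [13, 16]. Two steps are specific to the present problem. We need a reduction which works for *finite* groups of derived length three (Section 4). And we have to deal with ordinary quantifiers inside modular ones, which see much more than a group does (Section 5).

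The two main steps are proved in the body of the paper. The remaining proofs are given in the appendix.

## 2. Preliminaries

Alphabets are finite. For a word $w = w_1 \cdots w_n$ let $w_{<i} = w_1 \cdots w_{i-1}$ and $w_{>i} = w_{i+1} \cdots w_n$. In a group, we write $g^h = h^{-1}gh$ and $[g,h] = g^{-1}g^h$. The first two derived subgroups of $G$ are $G'$ and $G''$. Groups and words act on the right.

**Logic over Words.** We use the syntax of [5]. The atomic formulae are $\top$, $\bot$, the label predicates $\lambda(x) = a$, and the *numerical predicates* $x = y$, $x < y$, $x \leq y$, $\mathrm{suc}(x,y)$, $\min(x)$, $\max(x)$, empty, and $x \equiv r \pmod q$. The class FOMOD consists of all formulae built from these by Boolean connectives, the *ordinary* quantifiers $\exists x$ and $\forall x$, and the *modular* quantifiers $\exists^{r \bmod q} x$. The formula $\exists^{r \bmod q} x\, \varphi$ holds if the number of positions satisfying $\varphi$ is congruent to $r$ modulo $q$. The *moduli* $q$ are arbitrary positive integers. For a class $\mathcal F$ of formulae, $\mathcal F[\mathcal N]$ is its restriction to the numerical predicates in $\mathcal N$.

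**Fragments.** The *quantifier depth* of a formula is the largest number of nested quantifiers. The *modular depth* is the largest number of nested modular quantifiers. We consider three classes:

- $\mathcal D_k$ consists of all formulae in FOMOD of quantifier depth at most $k$.
- $\mathcal T_j$ consists of all formulae in $\mathrm{FOMOD}[<,\leq,=]$ of modular depth at most $j$ which use only the variables $x$ and $y$.
- $\mathcal U_j$ consists of all sentences $\forall x\, \psi$ in $\mathcal T_j[<]$ such that $\psi$ has no ordinary quantifier.

Note that $\mathcal U_j \subseteq \mathcal D_{j+1} \cap \mathcal T_j$. A language is *definable in* $\mathcal F$ if some sentence in $\mathcal F$ defines it.

**Congruences.** The following notions depend on an integer $m \geq 3$, which we omit from the notation. Let $u \sim_0 v$ if $|u| \equiv |v| \pmod m$ and the two words are both empty or both nonempty. Suppose $\sim_k$ is defined. The *$k$-profile* of position $i$ in $w$ is the triple consisting of the $\sim_k$-class of $w_{<i}$, the letter $w_i$, and the $\sim_k$-class of $w_{>i}$. Let $u \sim_{k+1} v$ if $u \sim_k v$ and, for every $k$-profile, the numbers of positions with this profile in $u$ and in $v$ are congruent modulo $m$ and are both zero or both nonzero. Each $\sim_k$ is a congruence of finite index.

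**Lemma 1** *If $u \sim_k v$, then $u$ and $v$ satisfy the same sentences in $\mathcal D_k$ all of whose moduli divide $m$.* □

**Lemma 2** *Let $h : A^* \to B^*$ be a morphism such that $u \sim_0 v$ implies $h(u) \sim_1 h(v)$. Then, for all $k$, $u \sim_k v$ implies $h(u) \sim_{k+1} h(v)$.* □

We reserve a letter $\bullet$ for padding. Let $w \mapsto \widehat w$ be the morphism which replaces every letter $a$ by $\bullet\, a\, \bullet^{m-2}$.

**Lemma 3** *Let $u$ and $v$ have length at least two. If they contain the same letters and the numbers of occurrences of each letter agree modulo $m$, then $\widehat u \sim_1 \widehat v$.* □

We also need the one-sided counterpart of $\sim_k$ which only counts. Let $\gamma_0$ be the morphism from $A^*$ onto the trivial group. Given a morphism $\gamma_k$ onto a finite group $G_k$, the *$k$-pair* of position $i$ in $w$ is $(\gamma_k(w_{<i}), w_i)$, and $\mathrm{supp}_k(w)$ is the set of $k$-pairs occurring in $w$. Let $\gamma_{k+1}(w)$ consist of $\gamma_k(w)$ and the number modulo $m$ of occurrences of each $k$-pair. This is a morphism into the semidirect product $(\mathbb Z/m\mathbb Z)^{G_k \times A} \rtimes G_k$, and we let $G_{k+1}$ be its image. Thus $G_k$ is a finite group of derived length at most $k$, and $\gamma_1$ counts letters modulo $m$. By induction, $u \sim_k v$ implies $\gamma_k(u) = \gamma_k(v)$.

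**Lemma 4** *Let $h : A^* \to B^*$ be a morphism and let $P, P' \in B^*$. Suppose that the $\sim_k$-classes of $P\,h(w)$ and of $h(w)\,P'$ depend only on $\gamma_k(w)$. Then the $\sim_{k+1}$-class of $P\,h(w)\,P'$ depends only on $\gamma_{k+1}(w)$ and $\mathrm{supp}_k(w)$.* □

**Automata.** Consider an alphabet with an involution $a \mapsto \bar a$ which contains the letter $\bullet = \bar\bullet$. For $w = w_1 \cdots w_n$ let $\bar w = \bar w_n \cdots \bar w_1$. A *marked automaton* $\Gamma$ consists of a finite set $Q$ of states, two distinct states $q_0$ and $q_1$, and a partial injection of $Q$ for every letter. We require that $\bar a$ acts as the inverse of $a$ and that $\bullet$ acts as the identity of $Q$.

To define the language of $\Gamma$, we add a new letter $\#$ which fixes $q_0$ and is undefined on all other states. Then $L(\Gamma)$ is the set of words $w$ over the enlarged alphabet for which $q_0 \cdot w$ is defined.

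**Tilings.** A *tiling system* is a nonempty finite set $T$ with two relations $E_1, E_2 \subseteq T \times T$. Let $e_1, e_2$ be the unit vectors of $\mathbb Z^2$. A *tiling* is a map $\theta : \mathbb Z^2 \to T$ with $(\theta(z), \theta(z+e_i)) \in E_i$ for all $z$ and $i$. It is *periodic* if it factors through $(\mathbb Z/N\mathbb Z)^2$ for some $N \geq 1$. Gurevich and Koryakov proved that it is undecidable whether a given tiling system has a periodic tiling [4].

## 3. Fragments with an Undecidable Definability Problem

The reduction rests on two opposite properties of marked automata. The first makes $L(\Gamma)$ easy to define, and the second makes it hard.

**Definition 1** *A marked automaton with state set $Q$ is* $j$-extendible *if the actions of the letters extend to permutations of a finite set $\Omega \supseteq Q$ which generate a group of derived length at most $j$.*

*It is* $j$-inseparable *if for every $m \geq 3$ there are words $X \sim_j Y$ with $q_0 \cdot X = q_0$ and $q_0 \cdot Y = q_1$.* ◇

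The main work lies in the following proposition, which is proved in Section 5.

**Proposition 1** *From a tiling system one can compute a finite list of marked automata over a fixed alphabet of $13$ letters such that:*

1. *If there is a periodic tiling, then some automaton in the list is $3$-extendible.*
2. *If there is no periodic tiling, then every automaton in the list is $3$-inseparable.* □

To reach the higher levels, we add a letter which switches all other letters on and off. Finding out whether a letter is switched on costs exactly one quantifier.

**Proposition 2** *From a marked automaton $\Gamma$ one can compute a marked automaton $\Gamma^\uparrow$ with one additional letter such that: If $\Gamma$ is $j$-extendible, then $\Gamma^\uparrow$ is $(j+1)$-extendible. If $\Gamma$ is $j$-inseparable, then $\Gamma^\uparrow$ is $(j+1)$-inseparable.* □

The next two propositions translate Definition 1 into logic.

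**Proposition 3** *If $\Gamma$ is $j$-extendible, then $L(\Gamma)$ is definable in $\mathcal U_j$.* □

**Proposition 4** *If $\Gamma$ is $j$-inseparable, then $L(\Gamma)$ is definable neither in $\mathcal D_{j+1}$ nor in $\mathcal T_j$.* □

Together they give our main result.

**Theorem 1** *Let $j \geq 3$ and let $\mathcal F$ be a class of formulae with*
$$\mathcal U_j \;\subseteq\; \mathcal F \;\subseteq\; \mathcal D_{j+1} \cup \mathcal T_j .$$
*Then it is undecidable whether a given regular language is definable in $\mathcal F$, even over a fixed alphabet of $j + 11$ letters.*

*Proof:* Given a tiling system, compute the list from Proposition 1 and apply Proposition 2 exactly $j-3$ times to each of its members. If there is a periodic tiling, then one of the resulting automata $\Gamma$ is $j$-extendible, and $L(\Gamma)$ is definable in $\mathcal F$ by Proposition 3. Otherwise all of them are $j$-inseparable, and none of their languages is definable in $\mathcal F$ by Proposition 4. A test for definability in $\mathcal F$ would therefore decide the existence of a periodic tiling. □

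**Corollary 1** *Let $k \geq 4$ and let $\mathcal N$ be a set of numerical predicates containing $<$. Definability in $\mathcal D_k[\mathcal N]$ is undecidable, and so is definability in its $n$-variable restriction for every $n \geq 2$. No algorithm computes, for every language definable in $\mathrm{FOMOD}[<]$, the least quantifier depth of a definition.*

*Proof:* The first statement is Theorem 1 for $j = k-1$. Definability in $\mathrm{FOMOD}[<]$ is decidable [16]. An algorithm for the least depth would thus decide definability in $\mathcal D_4[<]$. □

**Corollary 2** *For every $j \geq 3$, definability in $\mathcal T_j$ is undecidable.* □

**Corollary 3** *Let $k \geq 4$ and fix an alphabet of $k+10$ letters. There is no computable function $b$ such that every language which is definable in $\mathcal D_k[<]$ and accepted by an $n$-state deterministic automaton has a definition in $\mathcal D_k[<]$ with all moduli at most $b(n)$.*

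*Proof:* Up to equivalence, there are finitely many sentences of depth at most $k$ with moduli at most $b(n)$. They can be listed and translated into automata. Hence such a function would make definability in $\mathcal D_k[<]$ decidable. □

## 4. Tilings and Solvable Groups

Fix a tiling system $(T, E_1, E_2)$. Choose an odd prime $p > |T|$ and identify $T$ with a subset of $\{1, \ldots, p-1\}$. Consider the integer polynomials
$$f(\xi) = \prod_{\sigma \in T} (\xi - \sigma), \qquad f_\tau(\xi) = \prod_{\sigma \in T \setminus \{\tau\}} (\xi - \sigma) \quad \text{for } \tau \in T .$$
For $\sigma, \tau \in T$ we have $f_\tau(\sigma) \not\equiv 0 \pmod p$ if and only if $\sigma = \tau$.

Let $F$ be the free group on $a_1, \ldots, a_6$ and let
$$t = [a_3, a_5], \qquad s = [a_4, a_5], \qquad g = [[a_6, s], s] .$$
Then $t \in F'$ and $g \in F''$. For an element $\rho = \sum_i n_i h_i$ of the group ring $\mathbb Z[F]$ let $g^\rho = \prod_i (g^{h_i})^{n_i}$, with the factors in some fixed order. The finite set $R \subseteq F$ consists of $a_1$, $a_2$, $t$, and the elements $g^\rho$ where $\rho$ is one of
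$$p, \qquad a_i - 1, \qquad f(t), \qquad f_\sigma(t)\, f_\tau(t^{a_i}) \tag{1}$$
for $i \in \{1,2\}$ and $(\sigma,\tau) \in (T \times T) \setminus E_i$.

**Proposition 5** *The following hold:*

1. *Suppose there is a periodic tiling. Then $F$ acts on a finite set $\Omega$, through a group of derived length at most $3$, such that some point $q_0$ is fixed by all elements of $R$ and $q_1 = q_0 \cdot g$ differs from $q_0$. Moreover, $a_1$ and $a_2$ fix $q_1$, and each of $a_3, \ldots, a_6$ acts with order at most $p$.*
2. *Suppose there is no periodic tiling. Then $\varphi(g) \in \langle \varphi(R) \rangle$ for every morphism $\varphi$ from $F$ to a finite group of derived length at most $3$.*

*Proof:* (1) Let $\theta$ be a periodic tiling, viewed as a map from $(\mathbb Z/N\mathbb Z)^2$ to $\mathbb F_p \setminus \{0\}$. Let $\Omega$ be the vector space of all pairs $(\alpha, \beta)$ of maps from $(\mathbb Z/N\mathbb Z)^2$ to $\mathbb F_p$. For $i \in \{1,2\}$, the generator $a_i$ replaces each component $\alpha$ by the map $z \mapsto \alpha(z + e_i)$. The other generators act by
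$$(\alpha,\beta) \cdot a_3 = (\alpha\theta, \beta), \qquad (\alpha,\beta) \cdot a_4 = (-\alpha, \beta),$$
$$(\alpha,\beta) \cdot a_5 = (\beta, \alpha), \qquad (\alpha,\beta) \cdot a_6 = (\alpha, \beta + 1),$$
where products are pointwise and $1$ is the constant map. Their orders are at most $p$.

The linear maps which multiply the two components by nowhere vanishing functions form an abelian group. It contains $a_3$ and $a_4$, and it is normalized by the pairwise commuting maps $a_1, a_2, a_5$. Hence $a_1, \ldots, a_5$ generate a linear group of derived length at most $2$. Adding the translation $a_6$ gives derived length at most $3$.

We have $(\alpha,\beta) \cdot t = (\alpha\theta^{-1}, \beta\theta)$, and $s$ acts as multiplication by $-1$. The commutator of the translation by a vector $u$ with $s$ is the translation by $-2u$. Thus $g$ is the translation by $v = (0,4) \neq 0$. For $\rho$ in (1), the element $g^\rho$ is the translation by $v\rho$. Clearly $vp = 0$ and $v(a_i - 1) = 0$. On the second component, $t$ multiplies by $\theta$, and $t^{a_i}$ multiplies by $z \mapsto \theta(z + e_i)$. Since $f(\theta(z)) = 0$ for all $z$, we get $v f(t) = 0$. For $(\sigma,\tau) \notin E_i$ we have $f_\sigma(\theta(z))\, f_\tau(\theta(z+e_i)) = 0$ for all $z$, because $\theta$ is a tiling. So $v\rho = 0$ for all $\rho$ in (1). The claim follows with $q_0 = 0$ and $q_1 = v$.

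(2) Let $\varphi : F \to G$ be a morphism to a finite group of derived length at most $3$, let $H = \langle \varphi(R) \rangle$, and suppose $\varphi(g) \notin H$. We construct a periodic tiling. The group $G''$ is abelian and normal. Therefore $M = G''/(G'' \cap H)$, written additively, is a right $H$-module under conjugation. The class $v$ of $\varphi(g)$ in $M$ is nonzero. The elements $a_1$, $a_2$, and $t$ act on $M$ via $\varphi$, and by the definition of $R$ we have $v\rho = 0$ for all $\rho$ in (1).

For $z = (z_1,z_2) \in \mathbb Z^2$, let $t_z$ be the automorphism of $M$ induced by the conjugate of $t$ under $a_1^{z_1} a_2^{z_2}$. The subgroup $H \cap G''$ acts trivially on $M$, so any two elements of $H \cap G'$ induce commuting automorphisms. Hence the $t_z$ commute with one another and with the action of every element of $\langle a_1,a_2 \rangle'$. It follows that conjugation by $a_i$ maps $t_z$ to $t_{z + e_i}$.

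Let $K$ be the commutative ring of endomorphisms of $M$ generated by the $t_z$. Then $I = \{\rho \in K \mid v\rho = 0\}$ is a proper ideal of $K$. Since $a_i$ fixes $v$, the ideal $I$ is invariant under conjugation by $a_i$ and its inverse. Thus, for all $z$, it contains
$$p, \qquad f(t_z), \qquad f_\sigma(t_z)\, f_\tau(t_{z+e_i}) \quad \text{for } (\sigma,\tau) \notin E_i .$$
Let $\mathfrak m \supseteq I$ be a maximal ideal. The field $K/\mathfrak m$ has characteristic $p$. In this field $t_z$ is a root of $f$, so it equals a unique $\theta(z) \in T$. If $(\sigma,\tau) = (\theta(z), \theta(z+e_i))$ were not in $E_i$, then $f_\sigma(\sigma) f_\tau(\tau)$ would vanish in $\mathbb F_p$, which it does not. Hence $\theta$ is a tiling. It is periodic because $t_z$ depends only on $z$ modulo $|G|$. □

In particular, membership in the closure of a finitely generated subgroup of $F$ is undecidable for the topology given by the finite groups of derived length at most three. For derived length two this problem is decidable [9].

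## 5. From Groups to Automata

We now prove Proposition 1. The set $\Omega$ in Proposition 5 depends on the unknown tiling, but only a ball of computable radius around $q_0$ is relevant. We simply list all automata which could be this ball.

The difficulty is the second part of Proposition 1. The congruence $\sim_3$ is much finer than the one given by $\gamma_3$. For example, it sees the last letters of every prefix. We hide such information by padding. Since the letters act only partially, the padding must be chosen so that it can be read in the automaton.

*Proof of Proposition 1:* We keep the notation of Section 4. Let $A = \{a_1, \bar a_1, \ldots, a_6, \bar a_6\}$ and write the elements of $F$ as reduced words over $A$. We consider marked automata over $A \cup \{\bullet\}$. A state is *inner* if all letters are defined on it, and a path is *inner* if all its states are inner. A marked automaton is *admissible* if:

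(a) Every word in $R$ labels an inner path from $q_0$ to $q_0$, and $g$ labels an inner path from $q_0$ to $q_1$.

(b) Every word in $a_1^* \bar a_1^* a_2^* \bar a_2^* \cdots a_6^* \bar a_6^* A$ labels an inner path from $q_0$ and an inner path from $q_1$.

Admissibility is decidable. Let $\ell$ be $8p+1$ plus the largest length of a word in $R \cup \{g\}$. The list consists of all admissible automata with at most $13^{\ell+1}$ states, up to isomorphism.

Suppose there is a periodic tiling, and take the action on $\Omega$ from Proposition 5. Let $Q$ be the set of points reachable from $q_0$ by words of length at most $\ell+1$. Restricting all letters to $Q$ gives a $3$-extendible marked automaton with at most $13^{\ell+1}$ states. Every point reachable by a word of length at most $\ell$ is inner, so (a) holds. The letters $a_1, \bar a_1, a_2, \bar a_2$ fix $q_0$ and $q_1$, and the other eight letters have order at most $p$. Hence every point on a path in (b) is reachable from $q_0$ by a word of length at most $|g| + 8p + 1$. So (b) holds, and this automaton is in the list.

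Now suppose there is no periodic tiling. Let $\Gamma$ be admissible and let $m \geq 3$. We construct $X$ and $Y$ in four steps. The morphisms $\gamma_k$ are those on $A^*$, and $n = |G_3|$.

*Step 1.* We find $w_0, w_1 \in A^*$ such that $w_i$ labels an inner path from $q_0$ to $q_i$ and $\gamma_3(w_0) = \gamma_3(w_1)$.

Define $\varphi : F \to G_3$ by $\varphi(a_i) = \gamma_3(a_i)$. By Proposition 5 and since $G_3$ is finite, there is a concatenation $r$ of words in $R$ with $\varphi(r) = \varphi(g)$. By (a), the words $r$ and $g$ label inner paths from $q_0$ to $q_0$ and to $q_1$, respectively. In both words, replace every letter $\bar a_i$ by $\bar a_i (a_i \bar a_i)^{n-1}$. This only makes the paths move back and forth along their own edges. Moreover, $\gamma_3$ maps the substituted word to $\gamma_3(a_i)^{-1}$. The resulting words $w_0$ and $w_1$ therefore have the values $\varphi(r)$ and $\varphi(g)$ under $\gamma_3$.

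*Step 2.* We may assume in addition that $\mathrm{supp}_2(w_0) = \mathrm{supp}_2(w_1)$.

The word $S = (w_0 \bar w_0)^n (w_1 \bar w_1)^n$ labels an inner loop at $q_0$, and $\gamma_2(S)$ is trivial. Each $w_i$ occurs in $S$ after a prefix with trivial value under $\gamma_2$. Hence $\mathrm{supp}_2(S w_i) = \mathrm{supp}_2(S)$, and we replace $w_i$ by $S w_i$.

*Step 3.* We find $Z \in A^*$ which labels inner loops at both $q_0$ and $q_1$ and satisfies $\mathrm{supp}_1(Z) = G_1 \times A$.

For each $\nu \in G_1 = (\mathbb Z/m\mathbb Z)^A$ choose $u_\nu \in a_1^* \bar a_1^* \cdots a_6^* \bar a_6^*$ with $\gamma_1(u_\nu) = \nu$. Let $Z$ be the product of the words $(u_\nu\, a\, \bar a\, \bar u_\nu)^m$ over all $\nu \in G_1$ and $a \in A$. By (b), each factor labels inner loops at $q_0$ and $q_1$. Each factor has trivial value under $\gamma_1$, so the pair $(\nu,a)$ occurs in $Z$. Consequently, for every $w \in A^*$,
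$$\mathrm{supp}_1(Zw) = \mathrm{supp}_1(wZ) = G_1 \times A . \tag{2}$$

*Step 4.* Let $e = \widehat{u}$, where $u$ is the product of the words $a \bar a$ over all $a \in A$. Then $e$ labels a loop at every inner state. Define three morphisms on $A^*$ by
$$h(a) = e\, \widehat a\, e, \qquad h_1(a) = e\, e\, \widehat a, \qquad h_2(a) = \widehat a\, e\, e .$$
If $w$ labels an inner path from $q$ to $q'$, then $h(w)$ labels a path from $q$ to $q'$.

Let $i \in \{1,2\}$. Each of the words $e\, h_i(w)$ and $h_i(w)\, e$ has the form $\widehat{v}$, where $v \in A^*$ contains every letter of $A$ and $\gamma_1(v)$ is determined by $\gamma_1(w)$. By Lemma 3, their $\sim_1$-classes depend only on $\gamma_1(w)$. By Lemma 4, the $\sim_2$-class of $e\, h_i(w)\, e$ depends only on $\gamma_2(w)$ and $\mathrm{supp}_1(w)$.

Let $P = e\, e\, h(Z)$ and $P' = h(Z)\, e\, e$. Then
$$P\, h(w) = e\, h_1(Zw)\, e \qquad \text{and} \qquad h(w)\, P' = e\, h_2(wZ)\, e .$$
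By (2), the $\sim_2$-classes of these two words depend only on $\gamma_2(w)$. A second application of Lemma 4 shows that the $\sim_3$-class of $P\, h(w)\, P'$ depends only on $\gamma_3(w)$ and $\mathrm{supp}_2(w)$. By Steps 1 and 2, the words
$$X = P\, h(w_0)\, P' \qquad \text{and} \qquad Y = P\, h(w_1)\, P'$$
satisfy $X \sim_3 Y$. Both $P$ and $P'$ label loops at $q_0$ and at $q_1$. Therefore $q_0 \cdot X = q_0$ and $q_0 \cdot Y = q_1$. This shows that $\Gamma$ is $3$-inseparable. □

## 6. Conclusion

In the presence of modular quantifiers, quantifier depth is not an effective measure for regular languages. Definability with depth $k$ is undecidable for every $k \geq 4$, although definability in the whole logic is decidable. In two-variable logic, the same holds for every bound $j \geq 3$ on the modular depth. Thus a fragment can have a simple syntax and an algebraic description, and still admit no test for definability.

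Our reduction says nothing about quantifier depth below four. It also leaves open whether the modular depth is computable when both the number of variables and the ordinary quantifiers are unrestricted. Finally, it does not settle two-variable logic with unbounded modular depth. The proof of Proposition 5 uses the bound on the derived length to make the automorphisms $t_z$ commute, and we know of no substitute for this in arbitrary solvable groups.

# Appendix

## A. Proofs from Section 2

*Proof of Lemma 1:* We show a more general statement by induction on $k$. Let $u = u_0 c_1 u_1 \cdots c_n u_n$ and $v = v_0 c_1 v_1 \cdots c_n v_n$ with letters $c_i$ and with $u_i \sim_k v_i$. Let the moduli of $\varphi \in \mathcal D_k$ divide $m$, and interpret each free variable by the same distinguished letter $c_i$ in both words. We claim that $\varphi$ holds on $u$ if and only if it holds on $v$.

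Atomic formulae depend only on the letters $c_i$, their order, and the $\sim_0$-classes of the gaps between them. Boolean connectives are immediate. Suppose $\varphi$ is obtained by quantifying $x$ in $\psi \in \mathcal D_{k-1}$. Divide the possible positions of $x$ into groups. Each $c_i$ forms a group, and so do the positions of the $i$-th gap which have a given $(k-1)$-profile within this gap. By induction, $\psi$ has the same truth value on all members of a group, in both words. The sizes of a group in $u$ and in $v$ are congruent modulo $m$, and they are both zero or both nonzero. The claim follows for each kind of quantifier. □

*Proof of Lemma 2:* Suppose the claim holds for $k$, and let $u \sim_{k+1} v$. Then $h(u) \sim_{k+1} h(v)$. Every position of $h(u)$ lies at some offset in the image of a letter $u_i$. By the claim for $k$, its $(k+1)$-profile is determined by this offset and the $k$-profile of $i$. Hence the number of positions of $h(u)$ with a given $(k+1)$-profile is a linear combination of the numbers of positions of $u$ with the various $k$-profiles. The coefficients are nonnegative integers, and they are the same for $v$. This gives $h(u) \sim_{k+2} h(v)$. □

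*Proof of Lemma 3:* We have $\widehat u \sim_0 \widehat v$ and $|u| \equiv |v| \pmod m$. The word $\widehat u$ consists of $|u|$ blocks of length $m$. Its first and its last position carry $\bullet$, and each of them has a $0$-profile which occurs nowhere else. The $0$-profile of any other position is determined by its letter and its offset in the block. At offset $2$, the letter $a$ occurs as often as in $u$. At every other offset the letter is $\bullet$. It occurs $|u|-1$ further times at offsets $1$ and $m$, and $|u|$ times at the remaining offsets. The corresponding numbers for $\widehat v$ are congruent to these, and they vanish in the same cases. □

*Proof of Lemma 4:* The $\sim_k$-class of $P\,h(w)\,P'$ is determined by $\gamma_k(w)$, and so is the $k$-profile of each position in $P$ and in $P'$. Consider a position at a given offset in $h(w_i)$. Its $k$-profile is determined by the offset, the letter $w_i$, and the classes of $P\,h(w_{<i})$ and $h(w_{>i})\,P'$. These classes depend only on $\gamma_k(w_{<i})$ and on
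$$\gamma_k(w_{>i}) = \gamma_k(w_{<i}\, w_i)^{-1}\, \gamma_k(w) .$$
So once $\gamma_k(w)$ is fixed, the profile depends only on the offset and the $k$-pair of $i$. The number of positions with a given profile is then a constant plus a linear combination of the numbers of occurrences of the $k$-pairs in $w$, with nonnegative integer coefficients. Its residue modulo $m$ is determined by $\gamma_{k+1}(w)$, and whether it vanishes is determined by $\mathrm{supp}_k(w)$. □

## B. Proof of Proposition 2

Let $\Gamma$ have the alphabet $B$ and the state set $Q$. The automaton $\Gamma^\uparrow$ has the state set $Q \times \{0,1\}$ and the marked states $(q_0,0)$ and $(q_1,0)$. The letters of $B$ act on $Q \times \{0\}$ as in $\Gamma$, and they act as the identity on $Q \times \{1\}$. A new letter $c = \bar c$ exchanges $(q,0)$ and $(q,1)$ for every $q$.

Suppose $\Gamma$ extends to a permutation group $G$ on $\Omega$ of derived length at most $j$. Applying the same construction to $\Omega$ extends $\Gamma^\uparrow$ to a subgroup of $(G \times G) \rtimes \mathbb Z/2\mathbb Z$. This group has derived length at most $j+1$.

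Suppose $\Gamma$ is $j$-inseparable and let $m \geq 3$. For $a \in B$ let $v_a = a\, c\, r_a\, c$, where the word $r_a$ lists each letter of $B \setminus \{a\}$ once. Define a morphism $h$ by $h(a) = \widehat{v_a}$. On $Q \times \{0\}$, the word $h(a)$ acts like $a$. The words $v_a$ are permutations of one another. Hence, by Lemma 3, $u \sim_0 v$ implies $h(u) \sim_1 h(v)$. If $X \sim_j Y$ are words for $\Gamma$ as in Definition 1, then $h(X) \sim_{j+1} h(Y)$ by Lemma 2. These words lead from $(q_0,0)$ to $(q_0,0)$ and to $(q_1,0)$, respectively. □

## C. Proof of Proposition 3

We first recall how modular quantifiers compute in a solvable group; cf. [15, 16]. Let $\gamma : B^* \to G$ be a morphism to a finite group of derived length at most $j$. We claim that for each $g \in G$ there is a formula $\psi_g(x) \in \mathcal T_j[<]$ without ordinary quantifiers which holds at position $i$ of $w$ if and only if $\gamma(w_{<i}) = g$.

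For $j = 0$ take $\top$. Otherwise let $N$ be an abelian normal subgroup such that $G/N$ has derived length at most $j-1$. Choose a section $\sigma : G/N \to G$ with $\sigma(1) = 1$. Let $\kappa_l$ be the image of $w_1 \cdots w_l$ in $G/N$. Then
$$\gamma(w_{<i}) = \Big( \prod_{l < i} \sigma(\kappa_{l-1})\, \gamma(w_l)\, \sigma(\kappa_l)^{-1} \Big)\, \sigma(\kappa_{i-1}) .$$
The $l$-th factor lies in $N$ and depends only on $(\kappa_{l-1}, w_l)$. So $\gamma(w_{<i})$ is determined by $\kappa_{i-1}$ and by the numbers modulo $|N|$ of positions $l < i$ with a given value of $(\kappa_{l-1}, w_l)$. Let $\psi_\kappa$ for $\kappa \in G/N$ be the formulae given by induction. Then $\psi_g(x)$ can be chosen as a Boolean combination of the formulae $\psi_\kappa(x)$ and
$$\exists^{r \bmod |N|} y\; \big( y < x \wedge \lambda(y) = a \wedge \psi_\kappa(y) \big),$$
where $\psi_\kappa(y)$ arises from $\psi_\kappa(x)$ by exchanging the names $x$ and $y$. This proves the claim.

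Now let $\Gamma$ extend to a permutation group $G$ of derived length at most $j$. Extend $\#$ to the identity, and let $\gamma$ be the resulting morphism to $G$. Call $(g,a)$ *allowed* if $q_0 \cdot g$ is a state of $\Gamma$ on which $a$ is defined in $\Gamma$. As long as the run of $\Gamma$ on a word exists, it coincides with the run in the extension. Hence $L(\Gamma)$ is defined by
$$\forall x \bigvee_{(g,a) \text{ allowed}} \big( \psi_g(x) \wedge \lambda(x) = a \big) .$$
This sentence is in $\mathcal U_j$. □

## D. Proof of Proposition 4

Let $\Gamma$ be $j$-inseparable and let $\varphi$ be a sentence in $\mathcal D_{j+1} \cup \mathcal T_j$. Choose a common multiple $m \geq 3$ of its moduli and an upper bound $r \geq 1$ for its quantifier depth. We construct $u \in L(\Gamma)$ and $v \notin L(\Gamma)$ which $\varphi$ does not distinguish.

Let $X \sim_j Y$ be as in Definition 1. The profiles of $\bar w$ are the mirror images of the profiles of $w$. By induction, the involution therefore preserves every $\sim_k$, and we have $\bar X \sim_j \bar Y$. Choose $n \geq 1$ such that the $\sim_j$-class $\varepsilon$ of $(X \bar X \#)^n$ is idempotent. With $V = (X \bar X \#)^{n-1}$ let
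$$U_0 = X \bar X \#\, V, \qquad U_1 = Y \bar Y \#\, V, \qquad U = Y \bar X \#\, V .$$
All three words have the class $\varepsilon$. The words $U_0$ and $U_1$ label loops at $q_0$. The word $\bar X$ acts injectively and fixes $q_0$, so it does not map $q_1$ to $q_0$. Therefore $q_0 \cdot U$ is undefined.

Every $j$-profile of $U$ occurs in $U_0$ or in $U_1$. Indeed, the positions in the prefix $Y$ have the same profiles as in $U_1$, and all later positions have the same profiles as in $U_0$. Let
$$W = U_0 U_1, \qquad u = W^r\, W^r, \qquad v = W^r\, U^m\, W^r .$$
Then $u \in L(\Gamma)$ and $v \notin L(\Gamma)$. We identify the positions of $u$ with the corresponding positions of $v$.

**Bounded quantifier depth.** Suppose $\varphi \in \mathcal D_{j+1}$. Both $u$ and $v$ are products of blocks $U_0$, $U_1$, and $U$, so both have the class $\varepsilon$. Every position of $u$ has the same $j$-profile in $v$. In a block other than the first and the last one, the profile of a position arises from its profile within the block by multiplying with $\varepsilon$ on the left and on the right. Both $U_0$ and $U_1$ occur as such blocks in $u$. Hence the additional positions of $v$ only have profiles which already occur in $u$, and they contribute a multiple of $m$ to each of them. This shows $u \sim_{j+1} v$, and Lemma 1 applies.

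**Two variables.** Suppose $\varphi \in \mathcal T_j$. We use the morphisms $\gamma_i$ on the alphabet of $L(\Gamma)$. Since $\varepsilon$ is idempotent, $\gamma_j$ is trivial on $U_0$, $U_1$, and $U$. Let $i \leq j$. Then every copy of $W$ or $U$ in $u$ and $v$ has the same $i$-pairs as the word $W$ or $U$ itself, and every $i$-pair of $U$ occurs in $W$.

For $d \leq r$, call a position *$d$-outer* if it lies in the first $d$ or the last $d$ copies of $W$, and *$d$-central* otherwise. Let $\chi(x) \in \mathcal T_j$ have at most one free variable, quantifier depth at most $d$, modular depth at most $i$, and moduli dividing $m$. We claim:

(i) At every $d$-outer position, $\chi$ has the same truth value in $u$ and in $v$.

(ii) There is a set of $i$-pairs such that $\chi$ holds at a $d$-central position of $u$ or $v$ if and only if its $i$-pair belongs to this set.

If the claim holds for $d$ and $i$, then it also holds for all larger values up to $r$ and $j$. It is clear for atomic formulae, and it is preserved by Boolean connectives. The scope of a quantifier over $y$ is a Boolean combination of order comparisons between $x$ and $y$ and of formulae with at most one free variable. By distinguishing the cases $y < x$, $y = x$, and $y > x$, and the truth values of the subformulae about $x$, it suffices to consider formulae
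$$\mathsf Q y\, \big(y < x \wedge \psi(y)\big) \qquad \text{and} \qquad \mathsf Q y\, \big(x < y \wedge \psi(y)\big),$$
where $\mathsf Q$ is existential or modular and $\psi$ satisfies the claim for $d-1$. We call a position satisfying $\psi$ a *witness*.

Let $\mathsf Q$ be existential and consider the first formula. The $d$-th copy of $W$ is $(d-1)$-central and contains all $i$-pairs which occur in $u$ or $v$. If there is a $d$-central witness, then there is thus also a witness in this copy. So only $d$-outer witnesses matter, and these are the same in $u$ and $v$. This gives (i). At all $d$-central positions the formula has the same truth value, which gives (ii). The second formula is symmetric.

Let $\mathsf Q$ be modular. Then $\psi$ satisfies the claim for $i-1$, with some set $\Pi$ of $(i-1)$-pairs. The positions of $u$ are witnesses in $u$ exactly when they are witnesses in $v$, and the factor $U^m$ contains a multiple of $m$ witnesses. This gives (i) for both formulae. It also shows that the total numbers of witnesses in $u$ and $v$ agree modulo $m$.

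Now let $x$ be $d$-central. The number of witnesses before $x$ differs from the number of positions before $x$ with pair in $\Pi$ by a constant. This constant comes from the first $d$ copies of $W$ and is the same in both words. The number of positions before $x$ with pair in $\Pi$ is determined modulo $m$ by the value of $\gamma_i$ on the prefix before $x$. This gives (ii) for the first formula. For the second formula, subtract the witnesses up to and including $x$ from the total number.

This proves the claim. Applying (i) to the sentence $\varphi$, with $d = r$ and at the first position, shows that $\varphi$ holds on $u$ if and only if it holds on $v$. □
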